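# Superrigidity of higher rank lattices in arbitrary CAT(0) spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simple Lie group of real rank at least two. We prove that every non-evanescent action of $G$, or of a lattice in $G$, on a complete CAT(0) space fixes a point or preserves a convex rescaled copy of the symmetric space of $G$. This extends higher rank geometric superrigidity to arbitrary singular targets and answers a question of Caprace and Monod in higher rank. It also implies that these lattices have Farb's property $\mathrm{FA}_n$ for every $n$. The main step is a sharp spectral gap inequality for maps from flag manifolds to CAT(0) cones.

## 1. Introduction

Throughout, $G$ is a connected simple Lie group with finite centre and real rank $r\ge2$. Let $K$ be a maximal compact subgroup and $X=G/K$ the symmetric space, with base point $o$. CAT(0) spaces are complete and actions are isometric.

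A map $F:X\to Y$ is a *homothety* if $d(Fx,Fx')=\lambda\,d(x,x')$ for some constant $\lambda\ge0$. Its image is a point or a convex rescaled copy of $X$. Following Monod [M], an action is *evanescent* if there is an unbounded set on which each compact subset of the group has bounded displacement. On a proper space, this means that the group fixes a point at infinity.

**Theorem 1.** For every continuous non-evanescent action of $G$ on a CAT(0) space $Z$, there is a $G$-equivariant homothety $X\to Z$.

**Theorem 2.** Let $\Gamma<G$ be a lattice, uniform or not. For every non-evanescent action of $\Gamma$ on a CAT(0) space $Y$, there is a $\Gamma$-equivariant homothety $X\to Y$.

No smoothness, local compactness, dimension bound or extendability of geodesics is assumed.

**Corollary 3.** Let $\Gamma$ act, or $G$ act continuously, on a CAT(0) space $Y$.

(a) If $Y$ is proper or has finite telescopic dimension (for example, finite dimension), there is a fixed point at infinity or an equivariant homothety $X\to Y$.

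(b) If $Y$ is proper and noncompact and the action is cocompact, then $Y$ contains an invariant convex rescaled copy of $X$.

**Corollary 4.** Every simplicial action of $\Gamma$ on a piecewise Euclidean or piecewise hyperbolic CAT(0) complex with finitely many shapes of simplices has a fixed point. That is, $\Gamma$ has property $\mathrm{FA}_n$ for all $n$.

Some hypothesis is needed in Theorems 1 and 2. Let $Y$ be the $\ell^2$-product of the closed unit balls in the Euclidean cones over $2^{-n}X$, $n\ge1$, each based at the unit vector over $o$. Then $G$ and $\Gamma$ act on $Y$ without a fixed point, and $Y$ contains no geodesic ray.

### Previous results

After Margulis's theorem for algebraic targets, Mok–Siu–Yeung [MSY] and Jost–Yau [JY] proved geometric superrigidity of uniform lattices for smooth nonpositively curved targets. Superrigidity is also known for these targets:

- Euclidean buildings (Gromov–Schoen [GS], Breiner–Dees–Mese [BDM]);
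- complexes with a branching manifold structure (Daskalopoulos–Mese–Vdovina [DMV]);
- Hilbert manifolds of finite telescopic dimension (Duchesne [D]).

For general CAT(0) targets, Monod [M] and Gelander–Karlsson–Margulis [GKM] treated irreducible lattices in *products*. Caprace–Monod [CM1] treated certain boundedly generated nonuniform lattices acting on proper spaces.

Corollary 3(b) was known for geodesically complete $Y$, for proper actions of uniform lattices (Leeb [L]) and for $G$ [CM1]. Caprace and Monod [CM2, Question 7.2] asked whether a simple Lie group has a convex orbit without that assumption. "More optimistically", they asked the same for every non-evanescent action on a complete CAT(0) space. The answer is negative for $\mathrm{SO}(n,1)$, by Monod–Py [MP]. Theorem 1 answers both questions positively in higher rank.

Farb [Fa] proved $\mathrm{FA}_{r-1}$ for some nonuniform lattices. Frączyk–Lowe [FL] proved $\mathrm{FA}_{\lfloor n/8\rfloor-1}$ for uniform lattices in $\mathrm{SL}_n(\mathbb R)$. Bader–Bader–Bader–Sauer [BBBS] recently proved Farb's conjecture $\mathrm{FA}_{r-1}$ for lattices in semisimple groups with property (T). For simple $G$, Corollary 4 removes the dimension bound.

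### Method

Our argument loosely resembles the principle used by Guo [G] for harmonic maps between singular spaces, which goes back to Korevaar–Schoen and Jost. One minimizes a convex energy on a CAT(0) space of maps, and controls the minimizer by applying linear inequalities on the source to its compositions with distance functions.

For superrigidity we need inequalities with no loss in the constants. We compose with a Busemann function, split off the resulting scalar function, and repeat on the remainder while the reference measure moves as a martingale. The martingale is modelled on Eldan's stochastic localization [E]. The result is a sharp nonlinear spectral gap of the type studied by Wang [W] and Izeki–Nayatani [IN]. We apply it to a Euclidean simplex of compact subgroups of $G$, in the spirit of the angle criteria of Gersten–Stallings [St] and Kassabov [Ka].

## 2. CAT(0) preliminaries

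We use the following standard facts [BH, M].

**(C1)** Decreasing sequences of nonempty bounded closed convex sets have nonempty intersection. Hence continuous convex functions with bounded sublevel sets attain their minimum. A group with bounded orbits fixes a point in each nonempty invariant closed convex set. Projection to a closed convex set $F$ is 1-Lipschitz. If $p$ is the projection of $w\notin F$, then $\angle_p(w,p')\ge\pi/2$ for all $p'\in F\setminus\{p\}$.

**(C2)** In a quadrilateral, the sum of the squared diagonals is at most the sum of the squared sides. The angle sum is at most $2\pi$, with equality only if the quadrilateral spans a flat convex quadrilateral [BH, II.2.11].

**(C3)** A *cone* means a complete CAT(0) Euclidean cone, with vertex $0$. Put $|a|=d(a,0)$ and
$$\langle a,b\rangle=\tfrac12\big(|a|^2+|b|^2-d(a,b)^2\big).$$
The function $\langle\cdot,b\rangle$ is $|b|$-Lipschitz. The completed tangent cone $T_p$ of a CAT(0) space is a cone. The map $\log_p$ into $T_p$ is 1-Lipschitz and preserves distances to $p$.

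**(C4)** Let $\mu$ be a finite measure with compact support. If $p$ minimizes $\int d(\cdot,a)^2d\mu(a)$, then $\int\langle\log_pa,q\rangle\,d\mu(a)\le0$ for all $q\in T_p$. If $p\notin\operatorname{supp}\mu$ minimizes $\int d(\cdot,a)\,d\mu(a)$, the same holds with $\log_pa$ normalized to unit length. Both statements follow from the first variation formula.

**Lemma 5.** Let $C$ be a cone, $p\in C\setminus\{0\}$, and $y(a)=\langle a,p/|p|\rangle$. Then $T_pC=\mathbb R\times C'$ for a cone $C'$, and $\log_pa=(y(a)-|p|,\,a')$. The map $a\mapsto a'$ is 1-Lipschitz, and
$$|a|^2=y(a)^2+|a'|^2,\qquad \langle a,b\rangle\le y(a)y(b)+\langle a',b'\rangle.\tag{1}$$

*Proof.* Each $a\in C$ lies, together with the ray through $p$, in a flat sector or a line. So a dense subset of $T_pC$ lies on lines parallel to the radial line. The union of such lines is closed, so $T_pC$ splits [BH, II.2.14]. The factor $C'$ is the subcone orthogonal to the radial line.

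Computing in the sector gives the first coordinate of $\log_pa$. Then
$$|a'|^2=d(a,p)^2-(y(a)-|p|)^2=|a|^2-y(a)^2 .$$
Thus $a\mapsto(y(a),a')$ is 1-Lipschitz and preserves norms, which gives (1). ∎

## 3. A linear inequality in rank two

For the structure theory, see [Kn]. Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$. Fix a Cartan subspace $\mathfrak a\subset\mathfrak p$, with restricted roots $\Sigma$, Weyl group $W$, and $M=Z_K(\mathfrak a)$. There are orthogonal decompositions
$$\mathfrak k=\mathfrak k_0\oplus\bigoplus_{\alpha>0}\mathfrak k_\alpha,\qquad \mathfrak p=\mathfrak p_0\oplus\bigoplus_{\alpha>0}\mathfrak p_\alpha,$$
where $\mathfrak k_0=\operatorname{Lie}M$ and $\mathfrak p_0=\mathfrak a$. With indices read up to sign,
$$[\mathfrak k_\alpha,\mathfrak k_\gamma]\subset\mathfrak k_{\alpha+\gamma}+\mathfrak k_{\alpha-\gamma},\qquad[\mathfrak k_\alpha,\mathfrak p_\gamma]\subset\mathfrak p_{\alpha+\gamma}+\mathfrak p_{\alpha-\gamma}.$$
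For $h\in\mathfrak a$ and $\alpha>0$, the map $U\mapsto[U,h]$ is $\alpha(h)$ times a fixed isomorphism $\mathfrak k_\alpha\to\mathfrak p_\alpha$. The representation of $\mathfrak k$ on $\mathfrak p$ is faithful and irreducible.

**In Sections 3 and 4, assume $r=2$.**

Let $\omega_1,\omega_2$ be the unit vectors on the edges of the positive chamber. Then
$$\rho:=\langle\omega_1,\omega_2\rangle=\cos(\pi/m),\qquad m\in\{3,4,6\}.$$
Let $S_i<K$ be the stabilizer of $\omega_i$, and let $s\in S_1$ represent the reflection fixing $\omega_1$.

The flag manifolds $B=K/M$ and $B_i=K/S_i$ are quotients of $G$ by parabolic subgroups, and the projections $B\to B_i$ are $G$-equivariant. We regard maps on $B_i$ as maps on $B$. Let $b_0\in B$ be the base point. For $x\in X$, let $\nu_x$ be the probability measure on $B$ invariant under the stabilizer of $x$. Thus $\nu_{gx}=g_*\nu_x$.

For a pair $u=(u_1,u_2)$ of maps $u_i:B_i\to C$ into a cone, put
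$$\|u\|_x^2=\int\big(|u_1|^2+|u_2|^2\big)\,d\nu_x,\qquad Q_x(u)=\rho\|u\|_x^2-2\int\langle u_1,u_2\rangle\,d\nu_x .$$
For real-valued $y\in\mathcal H=L^2(B_1)\oplus L^2(B_2)$, put
$$\bar y_x=\int(y_1+y_2)\,d\nu_x,\qquad E_x(y)=Q_x(y)+\bar y_x^{\,2}.$$

Let $\mathcal F_o\subset\mathcal H$ consist of the pairs $y_i(kb_0)=\langle\xi,\operatorname{Ad}(k)\omega_i\rangle$ with $\xi\in\mathfrak p$. Put $\mathcal F_{go}=\{y\circ g^{-1}:y\in\mathcal F_o\}$. Since $\omega_2+s\omega_2=2\rho\,\omega_1$ and $\exp\mathfrak a$ fixes $b_0$ and $sb_0$,
$$y_2(b_0)+y_2(sb_0)=2\rho\,y_1(b_0)\qquad\text{for }y\in\mathcal F_x,\ x\in\exp(\mathfrak a)o.\tag{2}$$

**Proposition 6.** There is $\eta>0$ such that, for all $x\in X$ and $y\in\mathcal H$,
$$E_x(y)\ge\eta\inf_{f\in\mathcal F_x}\|y-f\|_x^2 .$$

*Proof.* By equivariance, take $x=o$. Identify $L^2(B_i)$ with the $S_i$-fixed vectors in the right regular representation $L^2(K)$. The form $E_o$ splits over the eigenspaces of the Casimir operator $-\sum U^2$, where $U$ runs over an orthonormal basis of $\mathfrak k$ adapted to the decomposition above. On constants, $E_o=(1+\rho)(y_1^2+y_2^2)$.

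Let $V$ be an eigenspace with eigenvalue $\kappa>0$, and let $f_i\in V$ be $S_i$-fixed.

*Step 1: the inequality.* Define a linear form on $\mathfrak a$ by
$$\lambda_i(h)=\sum_{\alpha(\omega_i)>0}\frac{\alpha(h)}{\alpha(\omega_i)}\sum_{U\in\mathfrak k_\alpha}|Uf_i|^2,$$
where the inner sum is over basis vectors. It is invariant under the reflection fixing $\omega_i$, because that reflection has a representative in $S_i$. Also $Uf_i=0$ for $U\in\mathfrak k_\alpha$ when $\alpha(\omega_i)=0$, so $\lambda_i(\omega_i)=\kappa|f_i|^2$. Hence $\lambda_i(h)=\kappa|f_i|^2\langle h,\omega_i\rangle$.

In $\kappa\langle f_1,f_2\rangle=\sum_U\langle Uf_1,Uf_2\rangle$, only roots positive on both $\omega_1$ and $\omega_2$ contribute. For these roots,
$$2\langle Uf_1,Uf_2\rangle\le\frac{\alpha(\omega_2)}{\alpha(\omega_1)}|Uf_1|^2+\frac{\alpha(\omega_1)}{\alpha(\omega_2)}|Uf_2|^2 .$$
Summing gives
$$2\kappa\langle f_1,f_2\rangle\le\lambda_1(\omega_2)+\lambda_2(\omega_1)=\kappa\rho\big(|f_1|^2+|f_2|^2\big).$$
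So $E_o\ge0$. Equality forces
$$\alpha(\omega_2)\,Uf_1=\alpha(\omega_1)\,Uf_2\qquad(\alpha>0,\ U\in\mathfrak k_\alpha).\tag{3}$$

*Step 2: the kernel.* Assume (3). Define $\Lambda:\mathfrak a\to V$ linearly by $\Lambda\omega_i=f_i$. By (3), $U\Lambda h=0$ for $U\in\mathfrak k_\alpha$ and $h\in\ker\alpha$. So we can extend $\Lambda$ linearly to $\mathfrak p$ by setting $\Lambda[U,h]=U\Lambda h$.

Put $\Theta(U,\xi)=U\Lambda\xi-\Lambda[U,\xi]$. Then $\Theta(\mathfrak k,\mathfrak a)=0$, and the Jacobi identity gives
$$\Theta([U,U'],\xi)=U\Theta(U',\xi)-U'\Theta(U,\xi)+\Theta(U,[U',\xi])-\Theta(U',[U,\xi]).\tag{4}$$
For $\xi=h\in\mathfrak a$, this says $\Theta(U,[U',h])=\Theta(U',[U,h])$. Choosing $h\in\ker\gamma\setminus\ker\alpha$, we get
$$\Theta(\mathfrak k_\gamma,\mathfrak p_\alpha)=0\quad\text{if $\gamma=0$ or $\gamma$ is not proportional to $\alpha$.}\tag{5}$$

Fix a line $l$ spanned by a root, and let $\mathfrak k_l,\mathfrak p_l$ be the sums of the $\mathfrak k_\alpha,\mathfrak p_\alpha$ over the roots in $l$. Take $U'\in\mathfrak k_l$, $\xi\in\mathfrak p_l$, and $U\in\mathfrak k_\gamma$ with $\gamma\notin l$. By (5) and the bracket relations, all terms of (4) other than $U\Theta(U',\xi)$ vanish. So that term vanishes too.

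These elements $U$ generate $\mathfrak k$. Indeed, their span is normalized by $\mathfrak k_0+\mathfrak k_l$, so they generate an ideal. The complementary ideal lies in $\mathfrak k_0+\mathfrak k_l$, and so kills a nonzero vector of $\mathfrak a$. By irreducibility it kills $\mathfrak p$, and hence it is zero.

Thus $\Theta(U',\xi)$ is $\mathfrak k$-invariant, and it vanishes because $\kappa>0$. So $\Theta=0$ and $\Lambda$ is $K$-equivariant. Therefore $f_i(k)=(\Lambda\operatorname{Ad}(k)\omega_i)(e)$, which shows that $(f_1,f_2)\in\mathcal F_o$.

*Step 3: the gap.* Let $\Pi_i$ denote averaging over the identity component $S_i^0$. These two groups generate $K$. So for some $n$ the analytic multiplication map $(S_1^0\times S_2^0)^n\to K$ has image of positive measure, and is therefore a submersion almost everywhere.

Hence $(\Pi_1\Pi_2)^n$ is convolution with an $L^1$ function, and is compact. It follows that the self-adjoint operator $\Pi_2\Pi_1\Pi_2$ is compact, and so is $\Pi_1\Pi_2$. Thus $E_o$ is represented by $\rho I$ plus a compact operator. It is nonnegative with kernel contained in $\mathcal F_o$, and the proposition follows. ∎

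## 4. The nonlinear inequality

A *configuration* is a pair of continuous maps $u_i:B_i\to C$ into a cone. It is *centred at* $x\in X$ if
$$\int\big(\langle u_1,q\rangle+\langle u_2,q\rangle\big)\,d\nu_x\le0\qquad\text{for all }q\in C.$$

**Theorem 7.** (a) If $v$ is centred at $x$, then $Q_x(v)\ge0$.

(b) Let $K$ act on $C$, fixing the vertex. Let $v$ be a $K$-equivariant configuration centred at $o$, and suppose that the $e_i=v_i(b_0)$ are unit vectors. Then $\angle(e_1,e_2)\ge\pi/m$. If equality holds, then $\angle(e_2,se_2)\ge2\pi/m$.

Fix $0<\varepsilon\le1$. Let $\mathsf Pf(x)$ be the average of $f(\exp_x\varepsilon\theta)$ over unit vectors $\theta\in T_xX$. The corresponding average of the measures $\nu_{x'}$ is invariant under the stabilizer of $x$, so it equals $\nu_x$.

By smoothness and homogeneity, there is $c_0$, independent of $\varepsilon$, such that $|d\nu_x/d\nu_{x'}-1|\le c_0\varepsilon$ whenever $d(x,x')=\varepsilon$. Put
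$$J_x(u)=Q_x(u)+2c_0^2\varepsilon^2\|u\|_x^2 .$$
For fixed $u$, the function $x\mapsto J_x(u)$ is continuous and $\mathsf P$-invariant.

**Lemma 8.** Let $u$ be centred at $x$, and let $d(x,x')=\varepsilon$. There are a real-valued configuration $y$ and a configuration $u'$ centred at $x'$, obtained from $u$ by composing with 1-Lipschitz maps satisfying (1), such that
$$J_{x'}(u)\ge E_{x'}(y)+J_{x'}(u').\tag{6}$$

*Proof.* Let $p\in C$ minimize $\int\sum_id(\cdot,u_i)^2\,d\nu_{x'}$. If $p=0$, take $y=0$ and $u'=u$.

Otherwise, apply Lemma 5 to the values of $u$. By (C4) in $T_pC=\mathbb R\times C'$, the configuration $u'$ is centred at $x'$ and $\bar y_{x'}=2|p|$. Since $u$ is centred at $x$, we have $\bar y_x\le0$. Therefore
$$0\le\bar y_{x'}\le\bar y_{x'}-\bar y_x\le\sqrt2\,c_0\varepsilon\|y\|_{x'} .$$
This gives $J_{x'}(y)\ge E_{x'}(y)$. Finally, (1) gives $J_{x'}(u)\ge J_{x'}(y)+J_{x'}(u')$. ∎

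### Proof of Theorem 7(a)

Rescale so that $|v_i|\le1$. Put
$$D(b,b')=\max_id\big(v_i(b),v_i(b')\big),\qquad\varphi(x)=\iint D\,d\nu_x\,d\nu_x .$$
Call a configuration $u$ *dominated* if $|u_i|\le1$ and $d(u_i(b),u_i(b'))\le D(b,b')$. Lemma 8 preserves this property.

Let $u$ be dominated and centred at some $x\in X$. We have
$$\langle u_i(b),u_j(b)\rangle\le\langle u_i(b'),u_j(b)\rangle+D(b,b').$$
Sum over $i,j$, integrate in $b'$ using centredness, and then integrate in $b$. This gives
$$(1+\rho)\|u\|_x^2\le Q_x(u)+4\varphi(x).\tag{7}$$

We claim that $J_x(u)\ge-4\mathsf P^n\varphi(x)$ for all such pairs $(u,x)$ and all $n\ge0$. For $n=0$ this follows from (7). If it holds for $n$, then (6) and Proposition 6 give $J_{x'}(u)\ge-4\mathsf P^n\varphi(x')$ for every $x'$ at distance $\varepsilon$ from $x$. Averaging over $x'$ gives the claim for $n+1$.

The walk $(x_n)$ with transition operator $\mathsf P$ comes from a bi-$K$-invariant random walk on $G$ whose support generates $G$ as a semigroup. By Furstenberg's proximality theorem for the flag manifold (see [BQ, Chapter 10]), $\nu_{x_n}$ converges almost surely to a Dirac mass. Since $D$ is continuous and vanishes on the diagonal, $\mathsf P^n\varphi(x)\to0$.

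Hence $J_x(v)\ge0$. Letting $\varepsilon\to0$ proves (a). ∎

### Proof of Theorem 7(b)

For the equality case we keep the walk close to a geodesic, using the following estimate.

**Lemma 9.** Let $a_t=\exp(th)$ with $h\in\mathfrak a$, let $\delta>0$, and take $\varepsilon=N^{-1/2}$. Let $O_n$ be the open $\delta$-ball about $a_{n/N}o$. Define $\pi_N=1_{O_N}$ and $\pi_n=1_{O_n}\mathsf P\pi_{n+1}$ for $n<N$. Then $\liminf_{N\to\infty}\pi_0(o)>0$.

*Proof.* Put $\psi=\delta^2-d(o,\cdot)^2$, $\chi=\max(\psi,0)^4\in C^3_c(X)$, and $\chi_n=\chi\circ a_{-n/N}$. Let $\mathcal L=\Delta/(2\dim X)-\partial_h$, where $\partial_h$ is the Killing field generating $a_t$.

On $O_0$ we have $\mathcal L\chi\ge\psi^2(c_1|\nabla\psi|^2-c_2\psi)$ with $c_1>0$. This is nonnegative near $\partial O_0$, so $\mathcal L\chi\ge-L\chi$ for some $L>0$. Taylor's formula and homogeneity give
$$\mathsf P\chi_{n+1}\ge(1-L/N)\chi_n-c_3N^{-3/2}\qquad\text{on }O_n .$$
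For $N>L$, backward induction gives, on all of $X$,
$$\delta^8\pi_n\ge(1-L/N)^{N-n}\chi_n-c_3(N-n)N^{-3/2}.$$
Thus $\liminf\pi_0(o)\ge e^{-L}$. ∎

The first assertion of (b) follows from (a), since $Q_o(v)=2\rho-2\langle e_1,e_2\rangle$. Assume from now on that $Q_o(v)=0$.

*Step 1: a test form.* For a configuration $u$ and $k\in K$, write $a=u_1(kb_0)$, $q=u_2(kb_0)$ and $q^*=u_2(ksb_0)$. Put
$$R_k(u)=|q|^2+\langle q,q^*\rangle+2\rho\langle a,q^*\rangle-4\rho^2|a|^2 .$$
The off-diagonal coefficients are positive. So in Lemma 8, (1) gives $R_k(u)\le R_k(y)+R_k(u')$.

For real-valued $u$, we have $R_k(u)=(q+q^*-2\rho a)(q+2\rho a)$. By (2), this vanishes when $k$ is the identity and $u\in\mathcal F_x$ with $x\in\exp(\mathfrak a)o$.

Since $se_1=e_1$, for every $k$ we have
$$R_k(v)=\langle e_2,se_2\rangle+1-2\rho^2=\langle e_2,se_2\rangle-\cos(2\pi/m).$$
We must show that this number is at most $0$.

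*Step 2: choice of a tube.* Fix $\tau>0$. For $h$ in the open chamber, $\nu_{\exp(th)o}\to\delta_{b_0}$ as $t\to\infty$. Choose such an $h$, large enough that $\int D(b_0,\cdot)\,d\nu_{a_1o}<\tau$, where $a_t=\exp(th)$.

Let $\Omega$ be the $\delta$-neighbourhood of $\{a_to:0\le t\le1\}$. By continuity and compactness, we can choose $\delta>0$ and an identity neighbourhood $\mathcal U\subset K$ so that:

- $\int D(b_0,\cdot)\,d\nu_x<\tau$ whenever $d(x,a_1o)<\delta$;
- $D(b_0,kb_0)<\tau$ for $k\in\mathcal U$;
- $R_k(y)\le\tau\|y\|_o^2$ for $k\in\mathcal U$, $x\in\Omega$ and $y\in\mathcal F_x$.

Let $R$ be the Haar average of $R_k$ over $\mathcal U$. It is a bounded quadratic form on $\mathcal H$. The norms $\|\cdot\|_x$ with $x\in\Omega$ are uniformly equivalent. Decompose $y$ into its $\|\cdot\|_o$-orthogonal projection to $\mathcal F_x$ and a remainder. Proposition 6 and Young's inequality then give
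$$R(y)\le2\tau\|y\|_o^2+A\,E_x(y)\qquad(x\in\Omega,\ y\in\mathcal H).\tag{8}$$
The constant $A$ depends on these choices but not on $\varepsilon$.

*Step 3: choice of a path.* Take $\varepsilon=N^{-1/2}$ with $N$ large. Since $J_o(v)=4c_0^2/N$, Lemma 9 shows that
$$\theta_N:=J_o(v)/\pi_0(o)\longrightarrow0 .$$
Start with $x_0=o$ and $v^0=v$. We construct points $x_n$, and configurations $y^n,v^n$ obtained from $v^{n-1}$ by Lemma 8, such that $\pi_n(x_n)>0$ and
$$\sum_{j=1}^nE_{x_j}(y^j)+J_{x_n}(v^n)\le\theta_N\pi_n(x_n).\tag{9}$$
This holds for $n=0$. Given step $n<N$, consider the function
$$\Phi(x')=\sum_{j\le n}E_{x_j}(y^j)+J_{x'}(v^n)$$
on the $\varepsilon$-sphere about $x_n$. It is nonnegative by (6), Proposition 6 and part (a). Its average is at most $\theta_N\mathsf P\pi_{n+1}(x_n)$. Hence some $x'$ on the sphere satisfies $\pi_{n+1}(x')>0$ and $\Phi(x')\le\theta_N\pi_{n+1}(x')$. Take $x_{n+1}=x'$. Then (6) gives (9) for $n+1$.

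*Step 4: conclusion.* We have $x_n\in O_n\subset\Omega$. By (9), both $\sum_nE_{x_n}(y^n)$ and $Q_{x_N}(v^N)$ are at most $\theta_N$.

Since $\varphi(x_N)\le2\tau$, inequality (7) gives $\|v^N\|_{x_N}^2\le\theta_N+8\tau$. As $v^N$ is dominated,
$$|v_i^N(kb_0)|\le\sigma:=(\theta_N+8\tau)^{1/2}+2\tau\qquad(k\in\mathcal U).$$
Hence $R(v^N)\le4\sigma$. By (1), $\sum_n\|y^n\|_o^2\le\|v\|_o^2=2$. Using (8),
$$R(v)\le\sum_{n=1}^NR(y^n)+R(v^N)\le4\tau+A\theta_N+4\sigma .$$
Let $N\to\infty$ and then $\tau\to0$. This gives $\langle e_2,se_2\rangle\le\cos(2\pi/m)$. ∎

## 5. Proof of Theorem 1

Now $r\ge2$ is arbitrary.

### A simplex of compact subgroups

Let $\alpha_1,\dots,\alpha_r$ be the simple roots, $\beta$ the highest root, and $\alpha_0=-\beta$. The angle between distinct $\alpha_i,\alpha_j$ is $\pi-\pi/m_{ij}$, with $m_{ij}\in\{2,3,4,6\}$. Up to scale there is exactly one linear relation among $\alpha_0,\dots,\alpha_r$, and all its coefficients are positive. In particular, for each $i$ there is a $j$ with $m_{ij}\ge3$.

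Let $I\subset\{0,\dots,r\}$ have one or two elements. Then $\Sigma_I=\Sigma\cap\sum_{i\in I}\mathbb Z\alpha_i$ is a root system with base $(\alpha_i)_{i\in I}$. Its root spaces generate a connected semisimple subgroup $G_I$ of rank $|I|$, with finite centre and maximal compact subgroup $L_I=G_I\cap K$. The group $M$ normalizes $L_I$. The group $L_i$ contains a representative $n_i$ of the reflection in $\alpha_i$. Moreover:

- if $m_{ij}=2$, then $G_i$ and $G_j$ commute;
- if $m_{ij}\ge3$, then $G_{ij}$ is simple, and the stabilizer in $L_{ij}$ of its chamber edge in $\ker\alpha_i$ is $(M\cap L_{ij})L_i$.

Fix $t>0$ and put $g_t=\exp(t\beta^\vee)$, where $\beta^\vee\in\mathfrak a$ is the coroot. Define walls in $\mathfrak a$ by $H_0=\{\beta=t\}$ and $H_i=\ker\alpha_i$ for $i\ge1$. Set
$$K_I=e^hL_Ie^{-h}\quad\Big(h\in\bigcap_{i\in I}H_i\Big),\qquad s_i=e^hn_ie^{-h}\quad(h\in H_i).$$
These do not depend on $h$, because $\bigcap_{i\in I}\ker\alpha_i$ centralizes $G_I$. We have $s_i\in K_i\subset K_{ij}$, $s_i^2\in M$, and $s_0=g_tn_0$.

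The groups $M,K_1,\dots,K_r$ generate $K$. Since $\mathfrak k$ is a maximal subalgebra, $K$ and $K_0$ generate $G$, and so do $K$ and $g_t$. By Baire's theorem, every compact subset of $G$ lies in a power of any compact symmetric generating set containing the identity. Non-evanescence therefore implies that the displacement of such a generating set has bounded sublevel sets in $Z$.

Let $F_i$ be the fixed set of $K_i$ in $Z$, and $Z^M$ that of $M$. For positive weights $\mu_0,\dots,\mu_r$, put
$$\mathcal E(w)=\sum_i\mu_i\,d(w,F_i)^2\qquad(w\in Z^M).$$
This convex function has bounded sublevel sets, so it attains its minimum.

**Proposition 10.** For every $w'\in Z$,
$$4\min\mathcal E\le\sum_i\mu_i\,d(w',s_iw')^2 .$$

*Proof.* Let $w$ minimize $\mathcal E$, and let $p_i$ be its projection to $F_i$. Each $p_i$ is $M$-fixed. Put $u_i=\log_wp_i$ and $d_i=|u_i|$.

The unique minimizer of $\sum\mu_id(\cdot,p_i)^2$ is $M$-fixed. This function dominates $\mathcal E$ on $Z^M$ and agrees with it at $w$, so its minimizer is $w$. By (C4),
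$$\sum_i\mu_i\langle u_i,q\rangle\le0\qquad(q\in T_w).\tag{10}$$

*Step 1: if $i\ne j$ and $d_i,d_j>0$, then*
$$\angle_w(p_i,p_j)\le\pi-\pi/m_{ij}.\tag{11}$$

Choose $p\in F_i\cap F_j$ as follows. If $m_{ij}=2$, let $p$ be the projection of $p_j$ to $F_i$. It lies in $F_j$ because $K_i$ and $K_j$ commute. If $m_{ij}\ge3$, let $p$ be a $K_{ij}$-fixed minimizer of
$$\int_{K_{ij}}\big(d(\cdot,kp_i)+d(\cdot,kp_j)\big)\,dk ,$$
which exists by (C1).

Suppose $p=p_i$. Then $p_i\in F_j$, so either $p_i=p_j$ or the triangle $w\,p_i\,p_j$ has angle at least $\pi/2$ at $p_j$. Thus $\angle_w(p_i,p_j)\le\pi/2$. So (11) holds, and strictly if $m_{ij}\ge3$. The case $p=p_j$ is the same.

Otherwise, we have $\angle_p(p_i,p_j)\ge\pi/m_{ij}$. For $m_{ij}=2$ this is (C1). For $m_{ij}\ge3$, let $L_{ij}\cong K_{ij}$ act on $T_p$. The unit vectors pointing to $p_i$ and $p_j$ are fixed by the stabilizers of the two chamber edges. Their orbits form a configuration, which is centred by (C4). So Theorem 7(b), applied to $G_{ij}$, gives the bound.

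The quadrilateral $w\,p_i\,p\,p_j$ has angles at least $\pi/2$ at $p_i$ and $p_j$. Hence (11) follows from (C2).

*Step 2: equality holds.* Put $\hat\alpha_i=\alpha_i/|\alpha_i|$. By (10) and (11),
$$0\ge\sum_{i,j}\mu_i\mu_j\langle u_i,u_j\rangle\ge\Big|\sum_i\mu_id_i\hat\alpha_i\Big|^2 .$$
If all $d_i$ vanish, the proposition is trivial. Otherwise the relation $\sum\mu_id_i\hat\alpha_i=0$ forces all $d_i$ to be positive, and equality holds in (11) for every pair.

*Step 3: $p_i$ is the midpoint of $w$ and $s_iw$.* Choose $j$ with $m=m_{ij}\ge3$. By Step 2 and (C2), the quadrilateral $w\,p_i\,p\,p_j$ is flat. It has right angles at $p_i$ and $p_j$, and angle $\pi/m$ at $p$. The equality case of Theorem 7(b) gives $\angle_p(p_j,s_ip_j)\ge2\pi/m$.

Put $\phi=\angle_p(p_i,w)$. Then
$$\angle_p(w,p_j)=\angle_p(s_iw,s_ip_j)=\pi/m-\phi .$$
The triangle inequality for angles gives $\angle_p(w,s_iw)\ge2\phi$. Hence
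$$d(w,s_iw)\ge2\,d(p,w)\sin\phi=2d_i .$$
Since $s_ip_i=p_i$, this proves the claim. In particular, $\log_w(s_iw)=2u_i$.

*Step 4.* Let $q=\log_ww'$. Since $s_i^2w=w$, we have $d(w,s_iw')=d(s_iw,w')$. Apply (C2) to the quadrilateral $w,w',s_iw',s_iw$, and then use (C3):
$$d(w',s_iw')^2\ge2d(w',s_iw)^2-4d_i^2-2|q|^2\ge4d_i^2-8\langle u_i,q\rangle .$$
Sum with the weights $\mu_i$ and apply (10). ∎

### Construction of the orbit

Let $\ell(g)=\inf_zd(z,gz)=\lim_nd(z,g^nz)/n$ be the translation length.

Fix $\epsilon>0$. For each $W$-conjugate $g$ of $g_t$, the set $\{z:d(z,gz)\le\ell(g_t)+\epsilon\}$ is nonempty, closed, convex and $\exp\mathfrak a$-invariant. Projection to any one of these sets is 1-Lipschitz and commutes with $\exp\mathfrak a$, so it preserves the others. Hence their intersection is nonempty.

The intersection is invariant under the compact group $N_K(\mathfrak a)$, so it contains a point $w'$ fixed by that group. Then $s_iw'=w'$ for $i\ge1$, and $s_0w'=g_tw'$.

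Apply Proposition 10 with $\mu_0=1$ and $\mu_1=\dots=\mu_r=n$, and let $\epsilon\to0$. The sets
$$\Big\{w\in Z^M:\ d(w,F_0)^2+n\sum_{i\ge1}d(w,F_i)^2\le\ell(g_t)^2/4\Big\}$$
are therefore nonempty. They are also bounded, closed, convex and decreasing in $n$. A point $z$ in their intersection is $K$-fixed and satisfies $d(z,g_tz)=d(z,s_0z)\le\ell(g_t)$.

Thus $Z_t=\{z\in Z^K:d(z,g_tz)=\ell(g_t)\}$ is nonempty for every $t>0$. It is bounded, closed and convex, and $Z_{t/2}\subset Z_t$. Choose $z\in\bigcap_nZ_{2^{-n}}$.

Put $\psi(h)=d(z,e^hz)$ for $h\in\mathfrak a$. This function is continuous, even, subadditive and $W$-invariant. For some $\lambda\ge0$ it equals $\lambda|h|$ on the dyadic multiples of $\beta^\vee$, and hence on $\mathbb R\beta^\vee$. Since $W\beta^\vee$ spans $\mathfrak a$, we have $\psi(h)=O(|h|)$. By subadditivity, the limits
$$\psi_0(h)=\lim_{t\downarrow0}\psi(th)/t,\qquad\psi_\infty(h)=\lim_{t\to\infty}\psi(th)/t$$
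exist, are seminorms, and satisfy $\psi_\infty\le\psi\le\psi_0$.

By (C2),
$$\psi(h+h')^2+\psi(h-h')^2\le2\psi(h)^2+2\psi(h')^2 .$$
Both seminorms inherit this inequality. Substituting $(h+h',h-h')$ for $(h,h')$ gives them the reverse inequality as well. So $\psi_0^2$ and $\psi_\infty^2$ are $W$-invariant quadratic forms.

Since $W$ is irreducible, both are multiples of $|h|^2$. Evaluating at $\beta^\vee$ gives $\psi_0=\psi_\infty=\psi=\lambda|\cdot|$. Finally, $G=K\exp(\mathfrak a)K$, so $go\mapsto gz$ is an equivariant homothety. ∎

## 6. Proof of Theorem 2

We use induction of actions, as in [M]. Replacing $Y$ by the closed convex hull of an orbit, assume that $Y$ is separable. Fix $y_0\in Y$ and a finite generating set $S$ of $\Gamma$. The function $\delta_S(y)=\max_{\gamma\in S}d(y,\gamma y)$ is convex with bounded sublevel sets. Hence
$$d(y,y_0)\le c\,(1+\delta_S(y))\tag{12}$$
for some constant $c$.

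**The induced space.** There is a Borel fundamental domain $\mathcal D$ with the following property. If $\gamma(g)\in\Gamma$ is defined by $g\in\gamma(g)\mathcal D$, then the word length satisfies $\int_{\mathcal D}|\gamma(gh)|_S^2\,dg<\infty$ for every $h\in G$. This is clear for uniform lattices. For nonuniform lattices it is Shalom's square-integrability theorem [Sh, §2], which rests on [LMR]. Normalize Haar measure so that $\mathcal D$ has measure one.

Put $f_0(g)=\gamma(g)y_0$. Let $Z$ be the space of measurable $\Gamma$-equivariant maps $f:G\to Y$, modulo null sets, at finite distance from $f_0$ for the metric
$$d_Z(f,f')^2=\int_{\Gamma\backslash G}d\big(f(g),f'(g)\big)^2dg .$$
This is a separable complete CAT(0) space. The group $G$ acts on it by $(hf)(g)=f(gh)$. The orbit maps are measurable, so the action is continuous by Steinhaus's theorem.

**The induced action is non-evanescent.** Let $T\subset Z$ be a set on which each compact subset of $G$ has bounded displacement. Choose a compact set $\Omega\subset\mathcal D$ of positive measure, and put $\Omega'=\Omega\cup S\Omega$.

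The map $\Omega'\to\Gamma\backslash G$ has bounded multiplicity. Substituting $g'=gh$, we see that
$$\iint_{\Omega'\times\Omega'}d\big(f(g),f(g')\big)^2\,dg\,dg'$$
is bounded for $f\in T$. Since $\gamma f(g)=f(\gamma g)$, the triangle inequality then bounds $\int_\Omega\delta_S(f(g))^2dg$. By (12), the functions $u_f=d(f,f_0)\in L^2(\Gamma\backslash G)$ are bounded in $L^2(\Omega)$.

Also,
$$\|hu_f-u_f\|_2\le d_Z(hf,f)+d_Z(hf_0,f_0).$$
By property (T) of $G$, the functions $u_f$ lie within bounded distance of the constants in $L^2(\Gamma\backslash G)$. The bound on $\Omega$ controls those constants. Thus $T$ is bounded.

**Return to $Y$.** Theorem 1 gives a $K$-fixed $f\in Z$ with $d_Z(f,hf)=\lambda\,d(o,ho)$ for all $h\in G$.

Put $w_h(g)=d(f(g),f(gh))$. Let $h=\exp\xi$ with $0\ne\xi\in\mathfrak p$. Then $w_{h^2}\le w_h+hw_h$ and $\|w_{h^2}\|_2=2\|w_h\|_2$. Strict convexity of $L^2$ gives $hw_h=w_h$. By Moore's ergodicity theorem, $w_h$ is constant, so it equals $\lambda\,d(o,ho)$.

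Since $f$ is $K$-fixed, this holds for every $h\in G$. By Fubini's theorem,
$$d\big(f(g),f(g')\big)=\lambda\,d(go,g'o)\tag{13}$$
for almost every pair $(g,g')$.

The set of $g$ for which (13) holds for almost every $g'$ is conull and $\Gamma$-invariant. For $g_1,g_2$ in this set, choose points $g'\to g_1$ that satisfy (13) with both. The triangle inequality then gives (13) for the pair $(g_1,g_2)$. So $go\mapsto f(g)$ is an equivariant homothety on a dense subset of $X$. It extends to $X$ by completeness. ∎

## 7. Proofs of the corollaries

*Proof of Corollary 3.* (a) An evanescent action on a proper space fixes a point at infinity. An evanescent action on a space of finite telescopic dimension fixes a point of $Y\cup\partial Y$ [CL, Proposition 1.8]. In the non-evanescent case, apply Theorem 1 or 2.

(b) Neither $G$ nor $\Gamma$ has a nonzero continuous homomorphism to $\mathbb R$. So a fixed point at infinity would give an invariant Busemann function. Such a function is unbounded, which contradicts cocompactness. A fixed point in $Y$ would make $Y$ compact. Now apply (a). ∎

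*Proof of Corollary 4.* Let $Y$ be the complex and $n$ its dimension. We make two observations.

First, any pointed ultralimit of $Y$, taken without rescaling, is a complex whose shapes are among those of $Y$. Indeed, the ultrapower of the abstract complex inherits these shapes, and its base component maps onto the ultralimit by a 1-Lipschitz map. Geodesics of bounded length in $Y$ consist of boundedly many segments, each lying in a simplex [BH, Chapter I.7]. Such chains of segments pass to the ultrapower, so the map is an isometry.

Second, if a Riemannian manifold embeds isometrically in such a complex, then some open subset of it lies in one simplex. To see this, take a point of the manifold whose carrier simplex has maximal dimension. Near that point the manifold lies in the carrier, so it has constant curvature there and dimension at most $n$. In particular, the complex contains neither $\mathbb R^{n+1}$ nor a rescaled copy of $X$.

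Put $Y_0=Y$. If the action on $Y_k$ is evanescent, there are arbitrarily long segments in $Y_k$ on which $\delta_S$ is uniformly bounded. The ultralimit based at their midpoints carries a $\Gamma$-action, and contains a line whose endpoints are fixed. Its parallel set is an invariant product $\mathbb R\times Y_{k+1}$. The action on $\mathbb R$ is by translations, so it is trivial.

Inductively, $\mathbb R^k\times Y_k$ embeds equivariantly in an iterated ultralimit of $Y$. So $k\le n$, and the process stops at a non-evanescent action. Theorem 2 and the second observation give a fixed point in that iterated ultralimit. Therefore $\inf_Y\delta_S=0$.

Pass to the barycentric subdivision, so that $\Gamma$ preserves the types of vertices. Barycentric coordinates are uniformly Lipschitz, so there is $\epsilon>0$ such that every $\epsilon$-ball lies in the open star of some vertex.

Choose $y$ with $\delta_S(y)<\epsilon$, and let $v$ be such a vertex for the ball about $y$. For $\gamma\in S$, the open stars of $v$ and $\gamma v$ both contain $\gamma y$. These two vertices have the same type, so $\gamma v=v$. Thus $\Gamma$ fixes $v$. ∎
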